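\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sM}{\mathcal M}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sW}{\mathcal W}
\newcommand{\sY}{\mathcal Y}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\CK}{\mathrm{CK}^{\mathrm{alg}}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\spe}{\operatorname{sp}}
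\newcommand{\red}{\mathrm{red}}
\newcommand{\CM}{\mathrm{CM}}

\begin{document}
\addtocounter{section}{-1}

\title[Algebraic equivalence and deformation equivalence]{Algebraic equivalence and deformation equivalence in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar and Tian showed that algebraically equivalent curves become deformation equivalent after a common tail is attached. We show that this fails in every higher dimension, and that the only obstruction lies in connective $K$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety. If two maps to $X$ deform to each other, their cycles are algebraically equivalent. In the other direction, an algebraic equivalence of effective cycles $Z_0$ and $Z_1$ only provides a family whose ends have cycles $Z_0+Z$ and $Z_1+Z$. These ends are usually non-reduced, and their parts over $Z$ are unrelated as schemes. For curves, Koll\'ar and Tian \cite[Theorem 1]{KT} proved a true converse. If maps $C_i\to X$ from nodal curves have algebraically equivalent cycles, there is a single map $R\to X$ such that suitable unions $C_i\cup R$ are deformation equivalent through nodal curves. We call such an $R$ a common tail. In this paper we decide when a common tail exists in dimension $d\ge2$, where we know of no earlier result.

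Algebraic equivalence is no longer enough. For each $d\ge2$ there are two smooth $d$-folds of degree $8$ in $\P^{d+2}$ which have no common tail at all (Proposition~\ref{prop:counter}). The reason is that a flat family preserves the class of the structure sheaf in $\CK_d(X)$, the Grothendieck group of sheaves of dimension at most $d$ modulo deformation. Gluing a fixed tail to a scheme $Y$ in different ways changes this class only by classes of smaller dimension which come from $Y$.

Our main result, Theorem~\ref{thm:maps}, says that there is no other obstruction. Finite maps $Y_i\to X$ from reduced schemes of pure dimension $d$ have a common tail if and only if the classes of the $\sO_{Y_i}$ agree up to such corrections. When they do, the tail and all members of the deformation can be taken reduced and of pure dimension. It follows that algebraic equivalence always lifts to deformation equivalence if the tail may be attached in two successive pieces (Corollary~\ref{cor:two}). The results hold in every characteristic.

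For subschemes of codimension at least two, the construction can be carried out inside $X$. Reduced subschemes $Z_i$ of pure dimension $d$ have the same class in $\CK_d(X)$ if and only if there is a reduced $R$, meeting them in hypersurface sections of equal degree, such that the $Z_i\cup R$ are connected through reduced subschemes (Theorem~\ref{thm:hilb}). This is a stable form, valid on every $X$, of Hartshorne's theorem \cite{Hartshorne} that the Hilbert schemes of $\P^n$ are connected. For two Cohen--Macaulay subschemes with no common component, one can take $R$ integral, and the two unions are then limits of a single one-parameter family of integral Cohen--Macaulay subvarieties (Theorem~\ref{thm:integral}).

Our families need not have normal crossings, and we assume that the given maps are finite. In these two respects the theorem of \cite{KT} is sharper for $d=1$. Alexeev and Knutson \cite{AK} showed that a family of reduced schemes finite over $X$ has a reduced limit after base change. This does not by itself produce a common tail, since the two ends of an algebraic equivalence then contain different covers of the auxiliary cycle $Z$.

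The proof rests on a moving lemma for sheaves, Theorem~\ref{thm:moving}, which removes multiplicities from the relations in $\CK_d(X)$. It has the two steps of Chow's moving lemma, a translation and a passage to a residual scheme; see \cite{Roberts} for cycles and \cite{Levine} for $K$-theory with supports. We first spread the sheaves out in a vector bundle over $X$, where their components can be pulled apart. We then link by a general complete intersection and project back to $X$. Linking above $X$ and projecting is a device from Hironaka's work on smoothing cycles \cite{Hironaka}, and the duality we use for linked schemes is that of Peskine and Szpiro \cite{PS}. To turn sheaves into subschemes we take the kernel of a surjection from an ideal sheaf, as in Ferrand's doubling construction \cite{Ferrand}. Our ideal is determinantal and its zero scheme has no component in common with the sheaf, which keeps the result reduced.

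\section{Preliminaries}

We work over an algebraically closed field $k$. Schemes are separated and of finite type over $k$, and sheaves are coherent. Curves which serve as bases of families are smooth and connected. Throughout, $X$ is a smooth connected projective variety of dimension $n$, with a very ample sheaf $\sO_X(1)$. The ideal of a closed subscheme $Z$ is written $I_Z$.

\subsection{Sheaves and families}
A {\em $d$-point} of a scheme $Y$ is a point whose closure has dimension $d$. A {\em $d$-sheaf} is a sheaf with proper support of dimension $\le d$. Its cycle $\cyc(F)$ is the sum of the closures of the $d$-points $x$, with multiplicities $\operatorname{length}F_x$. We call $F$ {\em multiplicity free} if all these lengths are $\le1$. Subquotients of multiplicity free sheaves are multiplicity free, and so are all sheaves of dimension $<d$.

Let $G_d(Y)$ be the Grothendieck group of $d$-sheaves on $Y$, with $G_{-1}(Y)=0$. By d\'evissage, an element of $G_d(Y)$ with zero cycle comes from $G_{d-1}(Y)$. Likewise, with or without properness of supports, an additive function on sheaves of dimension $\le d$ which vanishes in dimension $<d$ depends only on the cycle.

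A {\em family} on $Y$ over a curve $T$ is a sheaf $\sE$ on $Y\times T$, flat over $T$ and with support proper over $T$, whose fibers $\sE_t$ are $d$-sheaves. We say that $\sE$ {\em joins} $E$ and $E'$ if these are isomorphic to its fibers at two distinct marked points. We freely replace $T$ by an affine open subset containing the marked points, and call this shrinking $T$.

\begin{rems}\label{rems:joined}
(1) If $E_1$ is joined to $E_1'$ and $E_2$ to $E_2'$, then $E_1\oplus E_2$ is joined to $E_1'\oplus E_2'$. To see this, pull both families back to the normalization of an irreducible curve in $T_1\times T_2$ through the two pairs of marked points.

(2) An extension of $E''$ by $E'$ is joined to $E'\oplus E''$, by scaling the extension class.

(3) Suppose that $Y$ is projective and $T$ is affine. By Serre vanishing, a surjection of sheaves on $Y\times T$ is surjective on sections after a large twist. Thus for any sheaf $\sF$ on $Y\times T$, sections of $\sF_t(a)$ at finitely many given points $t$ lift to one section of $\sF(a)$ if $a\gg0$.
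\end{rems}

\subsection{Depth and duality}\label{sec:depth}
We say that a $d$-sheaf $F$ satisfies $(S_j)$ if
\[
\operatorname{depth}F_x\ge\min(j,\ d-\dim\overline{\{x\}})\quad\text{for all }x\in\Supp F.
\]
The condition $(S_0)$ is empty, $(S_1)$ says that all associated points are $d$-points, and $(S_d)$ says that $F$ is Cohen--Macaulay of pure dimension $d$. These conditions pass to extensions, summands and finite push-forwards. The kernel of a surjection from an $(S_d)$ sheaf to an $(S_j)$ sheaf is $(S_{j+1})$. A proper scheme $W$ is reduced of pure dimension $d$ if and only if $\sO_W$ is a multiplicity free $(S_1)$ $d$-sheaf.

In a flat proper family of schemes, each of the following is an open condition on the geometric fibers: being reduced of pure dimension $d$, being Cohen--Macaulay, and being integral \cite[12.2.1, 12.2.4]{EGA}. We write $\Hilb_d^\red(X)$ for the open subscheme of $\Hilb(X)$ of reduced subschemes of pure dimension $d$, and $\Hilb_d^{\red,\CM}(X)$ for its Cohen--Macaulay locus.

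Let $P$ be smooth and projective of dimension $d+q$. For an $(S_d)$ $d$-sheaf $F$ on $P$, set $F^\vee=\mathcal{E}xt^q(F,\omega_P)$. This is an exact duality on such sheaves, and it preserves cycles \cite[Theorem 3.3.10]{BH}. By Grothendieck duality it commutes with push-forward along a morphism which is finite on the support. It also applies fiber by fiber to a family with $(S_d)$ fibers, since such a family has a locally free resolution of length $q$ whose dual is a resolution on every fiber.

\subsection{Connective $K$-theory}
\begin{Def}
Let $\CK_d(X)$ be the quotient of $G_d(X)$ by the relations $[E]=[E']$, for $E$ joined to $E'$.
\end{Def}

This is the analog for algebraic equivalence of the connective $K$-group of \cite{Cai,DL}; we need nothing from that theory. Vector bundles act on $\CK_d(X)$ by tensor product. Let $A_d(X)$ be the group of $d$-cycles modulo algebraic equivalence.

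\begin{lem}\label{lem:exact}
The sequence $\CK_{d-1}(X)\to\CK_d(X)\xrightarrow{\cyc}A_d(X)\to0$ is exact.
\end{lem}

\begin{proof}
Joined sheaves have algebraically equivalent cycles, so $\cyc$ is defined, and it is clearly surjective. The algebraically trivial cycles are generated by the cycles of the elements $[\sO_{W_{t_0}}]-[\sO_{W_{t_1}}]$, where $W\subset X\times T$ is integral of dimension $d+1$ and dominates the curve $T$ \cite[\S10.3]{Fulton}. These elements vanish in $\CK_d(X)$. Hence an element of the kernel has a representative with zero cycle.
\end{proof}

Let $\sF$ be a sheaf on $X\times T$ whose support has fibers of dimension $\le d$. For a closed point $t$ put
\[
\spe_t(\sF)=[\sF\otimes k(t)]-[\mathrm{Tor}_1^{\sO_T}(\sF,k(t))]\in G_d(X).
\]
This is additive in $\sF$. It vanishes if $\sF$ is $\sO_T$-torsion, because the two terms are then the cokernel and kernel of an endomorphism of a $d$-sheaf. The quotient $\bar\sF$ of $\sF$ by its $\sO_T$-torsion is a family, and therefore
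\begin{equation}\label{eqn:sp}
\spe_t(\sF)=[\bar\sF_t].
\end{equation}
In particular the image of $\spe_t(\sF)$ in $\CK_d(X)$ is independent of $t$.

\section{Tails}

From now on we fix an integer $d$ with $1\le d\le n$.

\subsection{The obstruction}
Two proper $X$-schemes of dimension $\le d$ are {\em deformation equivalent} if they are connected by a finite chain of flat proper families $\sW\to T$ over curves, equipped with morphisms $\sW\to X$.

\begin{Def}
Let $Y$ and $R$ be proper $X$-schemes of dimension $\le d$. A {\em union} $Y\cup R$ is an $X$-scheme containing $Y$ and $R$ as closed $X$-subschemes, such that $I_Y\cap I_R=0$ and $\dim Y\cap R<d$. We call $R$ a {\em common tail} of $Y_1,\dots,Y_s$ if there are unions $Y_i\cup R$ which are deformation equivalent to each other.
\end{Def}

For every union we have the exact sequence
\begin{equation}\label{eqn:union}
0\to I_R\sO_Y\to\sO_{Y\cup R}\to\sO_R\to0.
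\end{equation}

\begin{lem}\label{lem:necessary}
Let $f_i:Y_i\to X$ be finite morphisms with a common tail $R$. Then $[f_{i*}(I_R\sO_{Y_i})]\in\CK_d(X)$ is independent of $i$.
\end{lem}

\begin{proof}
For a proper $g:W\to X$ with $\dim W\le d$, put $c(W)=\sum_a(-1)^a[R^ag_*\sO_W]$. Let $\sW\to T$ be a flat proper family of such schemes, with the induced map $h:\sW\to X\times T$. Derived base change gives $c(\sW_t)=\sum_a(-1)^a\spe_t(R^ah_*\sO_\sW)$. So $c(W)\in\CK_d(X)$ is a deformation invariant. By \eqref{eqn:union}, the class in the statement is $c(Y_i\cup R)-c(R)$.
\end{proof}

\subsection{The main results}

\begin{thm}\label{thm:maps}
Let $f_i:Y_i\to X$, $i=1,\dots,s$, be finite morphisms from reduced schemes of pure dimension $d$. The following are equivalent.
\begin{enumerate}
\item[(a)] The $Y_i$ have a common tail.
\item[(b)] There are $\tau_i\in G_{d-1}(Y_i)$ such that the class of $f_{i*}([\sO_{Y_i}]-\tau_i)$ in $\CK_d(X)$ is independent of $i$.
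\item[(c)] There are a reduced projective $X$-scheme $R$ of pure dimension $d$ and unions $Y_i\cup R$ which are deformation equivalent through reduced projective schemes of pure dimension $d$.
\end{enumerate}
Suppose in addition that $d\le n-2$ and that the $Y_i$ are subschemes of $X$, no two having a common component. Then in {\rm(c)} one can take $R\subset X$, with the unions formed in $X$ and lying in one connected component of $\Hilb_d^\red(X)$.
\end{thm}

\begin{cor}\label{cor:two}
The cycles $f_{i*}[Y_i]$ are algebraically equivalent if and only if there is a reduced $R'\subset X$ of pure dimension $d$ such that the maps $Y_i\amalg R'\to X$ satisfy Theorem~\ref{thm:maps}{\rm(c)}.
\end{cor}

For subschemes $R,Z\subset X$, we say that $R$ is {\em attached to $Z$ in degree $m$} if $I_R\sO_Z\cong\sO_Z(-m)$. This means that $R\cap Z$ is a Cartier divisor on $Z$ in the linear system $|\sO_Z(m)|$.

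\begin{thm}\label{thm:hilb}
Suppose $d\le n-2$, and let $Z_1,\dots,Z_s\subset X$ be reduced of pure dimension $d$. The following are equivalent.
\begin{enumerate}
\item[(a)] The classes $[\sO_{Z_i}]\in\CK_d(X)$ are equal.
\item[(b)] There is a subscheme $R$ of dimension $\le d$, attached to all the $Z_i$ in the same degree, such that the $Z_i\cup R$ lie in one connected component of $\Hilb(X)$.
\item[(c)] The same holds with $R$ reduced of pure dimension $d$, and with $\Hilb_d^\red(X)$ in place of $\Hilb(X)$.
\end{enumerate}
If the $Z_i$ are Cohen--Macaulay, then in {\rm(c)} one can take $R$ Cohen--Macaulay and use $\Hilb_d^{\red,\CM}(X)$.
\end{thm}

\begin{thm}\label{thm:integral}
Suppose $d\le n-2$. Let $Z_0,Z_1\subset X$ be reduced and Cohen--Macaulay of pure dimension $d$, with no common component and with the same class in $\CK_d(X)$. Then there is an integral Cohen--Macaulay $R\subset X$ of dimension $d$, attached to both in the same degree, such that $Z_0\cup R$ and $Z_1\cup R$ are fibers of a flat family of Cohen--Macaulay subschemes over a smooth connected curve, all of whose other fibers are integral.
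\end{thm}

\section{Moving in a vector bundle}\label{sec:bundle}

A relation in $\CK_d(X)$ involves sheaves with multiplicities, and different sheaves in the relation may share components. In this section we remove both defects, at the cost of leaving $X$.

\subsection{Separating summands}
Fix integers $l_1,l_2,\ldots\ge0$, among which every non-negative integer occurs infinitely often. Let $p:V_N\to X$ be the total space of $\bigoplus_{i\le N}\sO_X(l_i)$. We have the inclusions $X=V_0\subset V_1\subset\cdots$, and we regard a sheaf on $V_N$ as a sheaf on each larger $V_{N'}$. When $N$ does not matter we speak of a sheaf on $V$. Since $p$ is affine, a $d$-sheaf on $V$ has support finite over $X$.

Every finite $X$-scheme $f:U\to X$ embeds over $X$ in some $V_N$, by means of generating sections of $f_*\sO_U(l)$ for large $l$. In the same way a finite $(X\times T)$-scheme embeds in $V_N\times T$ when $T$ is affine.

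\begin{lem}\label{lem:linear}
Let $U$ be a finite $X$-scheme, $E$ a $d$-sheaf on $U$, and $g_0,g_1:U\to V_N$ two $X$-morphisms. Then $g_{0*}E$ and $g_{1*}E$ are joined. In particular, every $d$-sheaf $E$ on $V$ is joined to $p_*E$.
\end{lem}

\begin{proof}
Push the constant family forward by the finite morphism $U\times\A^1\to V_N\times\A^1$ given by $(1-t)g_0+tg_1$.
\end{proof}

\begin{Def}\label{def:approx}
Let $F_0,F_1$ be multiplicity free $d$-sheaves on $X$. We write $F_0\approx_jF_1$ if there are $d$-sheaves $\tilde F_0,\tilde F_1,G$ on $V$ such that $p_*\tilde F_i\cong F_i$, the sum $\tilde F_0\oplus\tilde F_1\oplus G$ is multiplicity free and $(S_j)$, and $\tilde F_0\oplus G$ is joined to $\tilde F_1\oplus G$.
\end{Def}

\begin{lem}\label{lem:separate}
Let $F_0,F_1$ on $X$ and $E_\alpha,E_\alpha'$ on $V$, $1\le\alpha\le r$, be multiplicity free $(S_j)$ $d$-sheaves. Suppose that $E_\alpha$ is joined to $E'_\alpha$ for each $\alpha$, and that
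\[
F_0\oplus\bigoplus_\alpha E_\alpha'\ \cong\ F_1\oplus\bigoplus_\alpha E_\alpha.
\]
Then $F_0\approx_jF_1$.
\end{lem}

\begin{proof}
Choose $N$ so that all the sheaves and families live on $V_N$, and $V_{N+1}=V_N\times\A^1$. For $\lambda\in k$, write $E[\lambda]$ for the sheaf $E$ placed on $V_N\times\{\lambda\}$. Take distinct scalars $\lambda_0,\dots,\lambda_r,\mu_0,\dots,\mu_r$ and put
\[
\tilde F_0=F_0[\lambda_0],\quad \tilde F_1=F_1[\mu_0],\quad
G'=\bigoplus_\alpha E'_\alpha[\lambda_\alpha],\quad G''=\bigoplus_\alpha E_\alpha[\mu_\alpha].
\]
The sum of these four sheaves is multiplicity free and $(S_j)$.

Let $\Phi$ be the sheaf displayed in the statement. Let $\theta_0$ be the endomorphism of $\Phi$ acting by $\lambda_0,\dots,\lambda_r$ on the summands of the first decomposition, and let $\theta_1$ act by $\mu_0,\dots,\mu_r$ on those of the second. Let the last coordinate of $V_{N+1}$ act on $\Phi$ by $(1-t)\theta_0+t\theta_1$. This defines a family on $V_{N+1}$ which joins $\tilde F_0\oplus G'$ to $\tilde F_1\oplus G''$.

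On the affine base of the family joining $E_\alpha$ to $E'_\alpha$, choose a function with values $\mu_\alpha$ and $\lambda_\alpha$ at the marked points. Using it as the last coordinate joins $E_\alpha[\mu_\alpha]$ to $E'_\alpha[\lambda_\alpha]$. So $G''$ is joined to $G'$. Adding the two families, we find that $G=G'\oplus G''$ has the required property.
\end{proof}

\subsection{Removing multiplicities}
Consider the monoid of isomorphism classes of finite direct sums of multiplicity free $d$-sheaves on $V$. Let $A$ be the quotient of its group completion by the relations $\langle E\rangle=\langle E'\rangle$, where $E$ and $E'$ are multiplicity free and joined. No condition is put on the other fibers of the family.

\begin{lem}\label{lem:phi}
There is an $A$-valued function $\phi$ on all $d$-sheaves on $V$, additive on exact sequences, with $\phi(E)=\langle E\rangle$ for $E$ multiplicity free.
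\end{lem}

\begin{proof}
By Remarks~\ref{rems:joined}(2), $\langle-\rangle$ is additive on exact sequences of multiplicity free sheaves. Every $d$-sheaf has a finite filtration with multiplicity free quotients; let $\phi$ be the sum of their classes. Any two such filtrations have refinements with isomorphic quotients, by Schreier's theorem. So $\phi$ is well defined, and it is then clearly additive.
\end{proof}

\begin{lem}\label{lem:push}
For every $d$-sheaf $E$ on $V$ we have $\phi(E)=\phi(p_*E)$.
\end{lem}

\begin{proof}
The function $\epsilon(E)=\phi(E)-\phi(p_*E)$ is additive. It vanishes in dimension $<d$ by Lemma~\ref{lem:linear}, so it depends only on $\cyc(E)$. We must show that $\epsilon(U):=\epsilon(\sO_U)$ vanishes for each integral proper $U\subset V$ of dimension $d$.

Suppose first that $U$ and $U'$ are birational over $X$, with common normalization $\tilde U$. The two push-forwards of $\sO_{\tilde U}$ to $V$ are multiplicity free, they are joined by Lemma~\ref{lem:linear}, and they have the same push-forward to $X$. Hence $\epsilon(U)=\epsilon(U')$. In particular $\epsilon(U)=0$ if $U\to p(U)$ has degree one.

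We now use induction on this degree. Write $k(U)=L(z)$ with $k(p(U))\subset L\subsetneq k(U)$, and embed the normalization $U'$ of $p(U)$ in $L$ into $V$. Let $z^e+a_1z^{e-1}+\dots+a_e$ be the minimal polynomial of $z$ over $L$. Choose $l$ and a non-zero $h\in H^0(U',\sO(l))$ such that all the $ha_i$ are regular. Let $w$ be an unused coordinate of $V$ of degree $l$, and take distinct $\lambda_1,\dots,\lambda_e\in k$. The polynomials
\[
w^e+ha_1w^{e-1}+\dots+h^ea_e\qquad\text{and}\qquad\prod_{i=1}^e(w-\lambda_ih)
\]
define subschemes $U_0$ and $U_1$ of $V$, finite and flat over $U'$. The first is integral and birational to $U$. The second is reduced, with $e$ components, each isomorphic to $U'$ over $X$. Linear interpolation between the two monic polynomials joins $\sO_{U_0}$ to $\sO_{U_1}$, and both sheaves push forward to $\bigoplus_{0\le i<e}p_*\sO_{U'}(-il)$. Therefore
\[
\epsilon(U)=\epsilon(\sO_{U_0})=\epsilon(\sO_{U_1})=e\cdot\epsilon(U')=0.\qedhere
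\]
\end{proof}

For the next step we need the reduced fiber theorem \cite[Tag 09IL]{Stacks}, in the following form. If $S$ is flat and of finite type over an affine curve $T$, there is a finite surjection of curves $T'\to T$ such that the normalization of $(S\times_TT')_\red$ is smooth over $T'$ at the generic points of all fibers.

\begin{lem}\label{lem:families}
If arbitrary $d$-sheaves $F$ and $F'$ on $X$ are joined on $X$, then $\phi(F)=\phi(F')$.
\end{lem}

\begin{proof}
Let $\sF$ be the family, over an affine curve $T$ with marked points $t_0,t_1$. After a finite base change, we may assume that the normalization $\nu:\tilde W\to W$ of each $(d+1)$-dimensional component $W$ of $\Supp\sF$ has generically reduced fibers over $T$.

The function $\delta=\phi\circ\spe_{t_0}-\phi\circ\spe_{t_1}$ is additive on sheaves supported in $\Supp\sF$. It vanishes on those of dimension $\le d$. Indeed, modulo torsion such a sheaf is a family with fibers of dimension $<d$, these fibers are multiplicity free, and \eqref{eqn:sp} applies. Thus $\delta(\sF)$ is an integral combination of the $\delta(\nu_*\sO_{\tilde W})$.

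Embed $\tilde W$ in $V_N\times T$. Then $\sO_{\tilde W}$ is a family on $V_N$ with multiplicity free fibers, so $\phi$ has the same value on the two marked fibers. By Lemma~\ref{lem:push} the same is true after pushing forward to $X$. Hence $\delta(\nu_*\sO_{\tilde W})=0$.
\end{proof}

\begin{prop}\label{prop:approx}
If multiplicity free $d$-sheaves $F_0,F_1$ on $X$ have the same class in $\CK_d(X)$, then $F_0\approx_0F_1$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:phi} and \ref{lem:families}, $\phi$ induces a homomorphism $\CK_d(X)\to A$. So $\langle F_0\rangle=\langle F_1\rangle$. By the definition of $A$, there is an isomorphism as in Lemma~\ref{lem:separate} after the same sum of multiplicity free sheaves is added to both sides. Each of these extra summands is joined to itself, so the lemma applies.
\end{proof}

\section{Residual schemes}\label{sec:residual}

In this section $d\le n-2$, and $p:P\to X$ is a $\P^N$-bundle with a very ample sheaf $\sO_P(1)$. We allow $N=0$, that is, $P=X$. Put $q=\dim P-d$, so that $q\ge N+2$. We use some Bertini-type properties of general complete intersections in $P$; these are stated and proved in Lemma~\ref{lem:bertini}.

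\subsection{From sheaves to subschemes}
Let $D\subset P$ be a subscheme and $I_D\to B(-m)$ a surjection of sheaves. For a quotient $B\to E$, we let $W(E)\subset P$ be the subscheme whose ideal is the kernel of $I_D\to E(-m)$. We have the exact sequence
\begin{equation}\label{eqn:W}
0\to E(-m)\to\sO_{W(E)}\to\sO_D\to0,
\end{equation}
and for a further quotient $E\to E'$ we have
\begin{equation}\label{eqn:WW}
I_{W(E')}/I_{W(E)}\cong\ker(E\to E')(-m).
\end{equation}

\begin{prop}\label{prop:subschemes}
Let $B_\nu$ be finitely many multiplicity free $d$-sheaves on $P$, with supports finite over $X$. Suppose given finitely many joined pairs $(E,E')$, where each member of each pair is a specified quotient of one of the $B_\nu$. Then there are an integer $m$, subschemes $D_\nu$ and surjections $I_{D_\nu}\to B_\nu(-m)$ such that:
\begin{enumerate}
\item $D_\nu$ is reduced, Cohen--Macaulay of pure dimension $d$ and finite over $X$, and it contains no $d$-point of $\Supp B_\nu$;
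\item for each given pair, $W(E)$ and $W(E')$ are fibers of a flat family of subschemes of $P$ over a curve.
\end{enumerate}
\end{prop}

By (1) and \eqref{eqn:W}, the sheaf $\sO_{W(E)}$ is then multiplicity free for every quotient $E$ of a $B_\nu$, and it is $(S_j)$ if $E$ is.

\begin{proof}
For each pair fix a joining family $\sE$ over an affine curve $T$. Take $a\gg0$, an integer $r\ge1$, and surjections $\sO_P(-a)^{r+1}\to B_\nu$, with kernels $Q_\nu$. By Remarks~\ref{rems:joined}(3), the induced maps to the marked fibers of $\sE$ lift to a map $\sO(-a)^{r+1}\to\sE$, which is surjective after shrinking $T$. Call its kernel $\sQ$. Since $\sE$ is flat, the fiber of $\sQ$ at a marked point is a subsheaf of $\sO_P(-a)^{r+1}$ containing the corresponding $Q_\nu$.

Let $\fa_\nu$ be the intersection of $\Ann B_\nu$ with the ideals $(\Ann\sE)\sO_{P\times t}$, taken over the marked fibers $\sE_t$ which are specified as quotients of $B_\nu$. Its zero set is $S_\nu:=\Supp B_\nu$. For $b\gg0$, choose general
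\[
y_1,\dots,y_{q-2}\in H^0(P,\fa_\nu(b)),\qquad\psi_\nu:\sO_P(-b)^r\to Q_\nu\subset\sO_P(-a)^{r+1}.
\]
Let $Y_\nu$ be the zero scheme of the $y_i$, and let $D_\nu\subset Y_\nu$ be defined by the maximal minors of $\psi_\nu$.

By Lemma~\ref{lem:bertini}, $Y_\nu$ is a complete intersection of dimension $d+2$, finite over $X$ and smooth off $S_\nu$. Off $S_\nu$ we have $Q_\nu=\sO_P(-a)^{r+1}$, and $Q_\nu(b-1)$ is globally generated. So the possible matrices $\psi_\nu$ generate all $1$-jets of matrices there, and a general one is transverse to the rank strata on $Y_\nu\setminus S_\nu$. Hence $D_\nu\setminus S_\nu$ has dimension $\le d$ and is smooth at its $d$-points. At a $d$-point $x$ of $S_\nu$ we have $B_{\nu,x}\cong k(x)$, so the image of $Q_{\nu,x}$ in $k(x)^{r+1}$ has dimension $r$. A general $\psi_\nu$ therefore has rank $r$ at $x$, and $x\notin D_\nu$.

It follows that $D_\nu$ has codimension at least two in $Y_\nu$. By the Hilbert--Burch theorem \cite[Theorems 20.15 and 18.18]{Eisenbud}, $D_\nu$ is Cohen--Macaulay of pure dimension $d$, and the signed minors give an exact sequence
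\[
0\to\sO_{Y_\nu}(-b)^r\xrightarrow{\psi_\nu}\sO_{Y_\nu}(-a)^{r+1}\to(I_{D_\nu}/I_{Y_\nu})(m)\to0,
\]
with $m=r(b-a)-a$. Being generically reduced, $D_\nu$ is reduced. This proves (1). The sheaf $B_\nu$ is an $\sO_{Y_\nu}$-module and $\psi_\nu$ lands in $Q_\nu$, so we obtain a surjection $I_{D_\nu}\to B_\nu(-m)$.

For (2), lift the two matrices at the marked points of $T$ to a map $\sO(-b)^r\to\sQ$, and lift the $y_i$ to sections of $(\Ann\sE)(b)$. This is possible since $b\gg0$. The lifts define subschemes $\sD\subset\sY\subset P\times T$. After shrinking $T$, their fibers have dimension $\le d$ and $\le d+2$ respectively. So $\sY$ is a complete intersection, and the Hilbert--Burch theorem applies again. It shows that $\sD$ is Cohen--Macaulay of pure dimension $d+1$, hence flat over $T$. It also gives a surjection $I_\sD\to\sE(-m)$, which restricts at the marked points to the maps already constructed. Let $\sW$ be defined by its kernel. Then $\sO_\sW$ is an extension of the flat sheaves $\sO_\sD$ and $\sE(-m)$. So $\sW$ is flat, with marked fibers $W(E)$ and $W(E')$.
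\end{proof}

\subsection{Linking}
\begin{Def}
An {\em admissible triple} $(B,F_0,F_1)$ on $P$ consists of a multiplicity free $d$-sheaf $B$ with support finite over $X$, and a subsheaf $F_0\oplus F_1\subset B$, such that $B/F_0$ is joined to $B/F_1$. The triple is {\em Cohen--Macaulay} if $F_0$, $F_1$ and $B/(F_0\oplus F_1)$ are $(S_d)$.
\end{Def}

\begin{prop}\label{prop:link}
Let $(B,F_0,F_1)$ be admissible, and let $\Sigma$ be a finite set of $d$-points of $X$. There is an exact sequence of $d$-sheaves on $P$, with supports finite over $X$,
\[
0\to K\to M\to F_0\oplus F_1\to0,
\]
with the following properties.
\begin{enumerate}
\item The preimages $M_0,M_1\subset M$ of $F_0,F_1$ are joined by a family $\sM$ whose support is finite over $X\times T$.
\item The cycle of $p_*K$ is a single subvariety with multiplicity one, whose generic point is not in $\Sigma$.
\item If $B$ is $(S_j)$, then $K$ is $(S_{j+1})$.
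\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:subschemes} to $B$ and the pair $(B/F_0,B/F_1)$, and let $\sW\to T$ be the resulting family. Put $\bar B=B/(F_0\oplus F_1)$. Let $C$ be the complete intersection of $q$ general sections of $I_{W(B)}(e)$, for $e\gg0$, and set
\[
K=(I_{W(B)}/I_C)(m),\qquad M=(I_{W(\bar B)}/I_C)(m).
\]
The exact sequence follows from \eqref{eqn:WW}, and $M_i=(I_{W(B/F_i)}/I_C)(m)$.

The sheaf $\sO_{W(B)}$ is multiplicity free, with support finite over $X$. By Lemma~\ref{lem:bertini}, $C$ is finite over $X$ and agrees with $W(B)$ at the $d$-points of $W(B)$. Moreover $C\setminus W(B)$ is smooth and irreducible, and it maps birationally to a subvariety of $X$ whose generic point is not in $\Sigma$. This gives (2). Since $K(-m)$ is the kernel of $\sO_C\to\sO_{W(B)}$, part (3) follows from \S\ref{sec:depth}.

The equations of $C$ vanish on both marked fibers of $\sW$. They therefore lift to sections of $I_\sW(e)$ which have these given values at both marked points. The lifts define a scheme $\sC\supset\sW$ with both marked fibers equal to $C$. After shrinking $T$, it is a flat family of complete intersections, finite over $X\times T$. Then $\sM=(I_\sW/I_\sC)(m)$ is flat, and it joins $M_0$ to $M_1$.
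\end{proof}

The following complement is needed only for Theorem~\ref{thm:integral}.

\begin{prop}\label{prop:dual}
If the triple $(B,F_0,F_1)$ is Cohen--Macaulay, then $(M^\vee,F_0^\vee,F_1^\vee)$ is a Cohen--Macaulay admissible triple, with joining family $\sM^\vee$ and with $M^\vee/(F_0^\vee\oplus F_1^\vee)=K^\vee$. The sheaves $M^\vee$ and $\sM^\vee$ are quotients of a line bundle $\omega_P(m')$ and of its pull-back to $P\times T$. If $P=X$, we can arrange that the cycle of every unmarked fiber of $\sM^\vee$ is a single subvariety with multiplicity one.
\end{prop}

\begin{proof}
The schemes $W(B)$, $W(B/F_i)$ and $W(\bar B)$ are now reduced and Cohen--Macaulay. We shrink $T$ at the outset so that all fibers of $\sW$ are too. Then $K$, $M$ and the fibers of $\sM$ are $(S_d)$. The sheaf $M$ is multiplicity free, because $C$ is reduced. Dualizing the sequence of Proposition~\ref{prop:link} gives the first assertion, as $M_i^\vee=M^\vee/F_{1-i}^\vee$.

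The inclusion $M\subset\sO_C(m)$ has $(S_d)$ cokernel, so its dual $\omega_P(qe-m)|_C\to M^\vee$ is surjective. The same argument applies to $\sM\subset\sO_\sC(m)$.

Suppose $P=X$, and fix a third point $t\in T$ before choosing $e$. When we lift the equations of $C$, we can require that their values at $t$ be general sections of $I_{\sW_t}(e)$. By Lemma~\ref{lem:bertini}, $\sC_t$ has dimension $d$, so $t$ can be kept when $T$ is shrunk, and $\cyc(\sM_t)$ is a single subvariety with multiplicity one. Thus $\sM_t^\vee$ is a line bundle on an integral subscheme. Integrality is an open condition, so it remains to delete finitely many unmarked points of $T$.
\end{proof}

\section{The moving lemma and the main theorems}

\subsection{A moving lemma for sheaves}
In this subsection $d\le n-2$.

\begin{thm}\label{thm:moving}
Let $1\le j\le d$, and let $F_0,F_1$ be multiplicity free $(S_j)$ $d$-sheaves on $X$ with the same class in $\CK_d(X)$. Then $F_0\approx_jF_1$. Moreover, for every finite set $\Sigma$ of $d$-points there are a multiplicity free $(S_j)$ $d$-sheaf $K$ on $X$, vanishing at $\Sigma$, and multiplicity free extensions
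\[
0\to K\to M_i\to F_i\to0,\qquad i=0,1,
\]
such that $M_0$ is joined to $M_1$ on $X$.
\end{thm}

\begin{proof}
We have $F_0\approx_{j-1}F_1$, by Proposition~\ref{prop:approx} if $j=1$ and by induction otherwise. Take $\tilde F_0,\tilde F_1,G$ as in Definition~\ref{def:approx}, with a joining family on $V_N$, and let $P$ be the projective completion of $V_N$. Then $(\tilde F_0\oplus\tilde F_1\oplus G,\tilde F_0,\tilde F_1)$ is an admissible triple on $P$. Enlarge $\Sigma$ so that it contains the $d$-points of $\Supp F_0$ and $\Supp F_1$. Applying Proposition~\ref{prop:link} and pushing forward to $X$ gives $K$, $M_0$ and $M_1$.

Consecutive terms of the sequence
\begin{equation}\label{eqn:chain}
F_0\oplus K,\qquad M_0,\qquad M_1,\qquad F_1\oplus K
\end{equation}
are joined, and all four are multiplicity free and $(S_j)$. Lemma~\ref{lem:separate}, applied to these three pairs, gives $F_0\approx_jF_1$.
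\end{proof}

\begin{prop}\label{prop:tail}
Let $B$ be a multiplicity free $d$-sheaf on $X$, and let $F_1,\dots,F_s$ be $(S_1)$ quotients of $B$ with the same class in $\CK_d(X)$. Let $Z_i$ be the reduced support of $F_i$. Then there are an integer $m$ and a reduced $R\subset X$ of pure dimension $d$, containing no component of any $Z_i$, such that $I_R\sO_{Z_i}\cong F_i(-m)$ and the $Z_i\cup R$ lie in one connected component of $\Hilb_d^\red(X)$. If the $F_i$ are $(S_d)$, one can take $R$ Cohen--Macaulay and use $\Hilb_d^{\red,\CM}(X)$.
\end{prop}

\begin{proof}
Take $j=1$, or $j=d$ for the last assertion. For $i=2,\dots,s$ in turn, apply Theorem~\ref{thm:moving} to $F_1$ and $F_i$. Choose the resulting sheaf $K_i$ to vanish at the $d$-points of the supports of $B,K_2,\dots,K_{i-1}$. Put $G=\bigoplus_iK_i$. Adding $\bigoplus_{l\ne i}K_l$ to each term of \eqref{eqn:chain} gives a chain of three joined pairs from $F_1\oplus G$ to $F_i\oplus G$. All its terms are multiplicity free and $(S_j)$.

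We apply Proposition~\ref{prop:subschemes}, with $P=X$, to all the pairs in these chains. As the sheaves $B_\nu$ we take $B\oplus G$ and the two middle terms of each chain. Each middle term is regarded as a quotient of itself, and each $F_i\oplus G$ as a quotient of $B\oplus G$. The subschemes $W(E)$ attached to the terms $E$ of the chains are reduced and $(S_j)$. After shrinking the bases, so are all fibers of the connecting families. Hence the $W(F_i\oplus G)$ lie in one connected component of the stated open subscheme of $\Hilb(X)$.

Regard $G$ as a quotient of $B\oplus G$ as well, and put $R=W(G)$. This scheme is reduced and $(S_j)$, and it contains no $d$-point of $\Supp B$. The reduced scheme $W(F_i\oplus G)$ has underlying set $Z_i\cup R$, so it equals $Z_i\cup R$. Finally, $I_R\sO_{Z_i}=I_R/I_{Z_i\cup R}\cong F_i(-m)$ by \eqref{eqn:WW}.
\end{proof}

\subsection{Subschemes}

\begin{proof}[Proof of Theorem~\ref{thm:hilb}]
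For (a)$\Rightarrow$(c) and the last assertion, apply Proposition~\ref{prop:tail} with $B=\sO_{Z_1\cup\dots\cup Z_s}$ and $F_i=\sO_{Z_i}$. Clearly (c) implies (b). If (b) holds, the $Z_i\cup R$ are connected by a chain of flat families over curves. By \eqref{eqn:union} the classes $[\sO_{Z_i}(-m)]$ are equal, and twisting gives (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
The sheaves $F_i=\omega_X|_{Z_i}$ have the same class, so $F_0\approx_dF_1$ by Theorem~\ref{thm:moving}. This gives a Cohen--Macaulay admissible triple on the projective completion of some $V_N$. Apply Propositions~\ref{prop:link} and \ref{prop:dual}, with $\Sigma$ the set of generic points of $Z_0\cup Z_1$, and push forward to $X$. Since $Z_0$ and $Z_1$ have no common component, the push-forward is still multiplicity free. We obtain a Cohen--Macaulay admissible triple $(B',F_0^\vee,F_1^\vee)$ on $X$.

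Apply the same two propositions to this triple, now with $P=X$. We obtain a Cohen--Macaulay admissible triple $(B'',F_0,F_1)$, in which $B''$ and the joining family are quotients of $L=\omega_X(m')$ and of its pull-back. The quotient $B''/(F_0\oplus F_1)$ is $L|_R$ for an integral Cohen--Macaulay subscheme $R$, and $B''/F_{1-i}=L|_{Z_i\cup R}$. Hence
\[
I_R\sO_{Z_i}\cong F_i\otimes L^{-1}=\sO_{Z_i}(-m').
\]
The joining family, tensored with $L^{-1}$, is the structure sheaf of the required family of subschemes.
\end{proof}

\subsection{Finite maps}
We return to arbitrary $d\le n$. We first replace the virtual corrections $\tau_i$ by subschemes.

\begin{lem}\label{lem:ideals}
Assume Theorem~\ref{thm:maps}{\rm(b)}. Then there are ideals $J_i\subset\sO_{Y_i}$, with $\sO_{Y_i}/J_i$ of dimension $<d$, such that $[f_{i*}J_i]\in\CK_d(X)$ is independent of $i$.
\end{lem}

\begin{proof}
We show, by descending induction on $j$, that there are such ideals $J_i$ and elements $\tau_i\in G_j(Y_i)$ for which $\xi=f_{i*}([J_i]-\tau_i)$ is independent of $i$. The case $j=d-1$ is the hypothesis, and the case $j=-1$ is the lemma.

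Suppose that this holds for some $j\ge0$. Choose $d-j$ hypersurfaces of large degree $e$ in $X$ which contain the images of all components of the $j$-cycles $\cyc(\tau_i)$, and which cut each $Y_i$ in dimension $j$. Put $\kappa=(1-[\sO_X(-e)])^{d-j}$. The Koszul homology of $J_i$ with respect to these hypersurfaces defines an element $\rho_i\in G_j(Y_i)$ which maps to $\kappa[J_i]$ in $G_d(Y_i)$. The coefficients of its cycle are Samuel multiplicities. So this cycle is effective and contains every component of $\cyc(\tau_i)$. The element $\sigma_i=\rho_i-\kappa\tau_i$ has the same cycle, and it maps to $\kappa\xi$ in $\CK_d(X)$.

Take an integer $u$ so large that all the cycles $\cyc(\tau_i+u\sigma_i)$ are effective. Choose $J_i'\subset J_i$ such that $J_i/J_i'$ is a $j$-sheaf with this cycle. This is done by repeatedly taking the kernel of a non-zero map to the residue field of a $j$-point. Then
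\[
\tau_i'=\tau_i+u\sigma_i-[J_i/J_i']
\]
has zero cycle, so it comes from $G_{j-1}(Y_i)$. The class $f_{i*}([J_i']-\tau_i')=\xi-u\kappa\xi$ is independent of $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Clearly (c) implies (a). By Lemma~\ref{lem:necessary}, (a) implies (b), with $\tau_i=[\sO_{Y_i\cap R}]$. Assume (b), and take the $J_i$ as in Lemma~\ref{lem:ideals}.

If $d\le n-2$ and the $Y_i$ are subschemes with no common components, apply Proposition~\ref{prop:tail} with $B=\bigoplus_iJ_i$ and $F_i=J_i$. This proves the last assertion.

In general, embed $Y_1\amalg\dots\amalg Y_s$ in $V_N$, with $N\ge2$, and let $P$ be the projective completion of $V_N$. By Lemma~\ref{lem:linear}, $J_i$ is joined on $P$ to the sheaf $f_{i*}J_i$ on the zero section. So the $J_i$ have the same class in $\CK_d(P)$. As $d\le\dim P-2$, we may apply Proposition~\ref{prop:tail} with $P$ in place of $X$. Composing with $P\to X$ gives (c).
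\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
If the $Y_i\amalg R'$ satisfy (c), they satisfy (b), and applying $\cyc$ shows that the cycles $f_{i*}[Y_i]$ are algebraically equivalent. Conversely, suppose that they are. By Lemma~\ref{lem:exact}, each $[f_{i*}\sO_{Y_i}]-[f_{1*}\sO_{Y_1}]$ is a combination of classes $[\sO_U]$, with $U\subset X$ integral of dimension $<d$. Choose a reduced $R'$ of pure dimension $d$ containing all these $U$. Then the $Y_i\amalg R'$ satisfy (b), with $\tau_i\in G_{d-1}(R')$.
\end{proof}

\section{Examples}

\subsection{Curves and higher dimension}
The group $\CK_0(X)$ is generated by the class of any one point. So for $d=1$, Lemma~\ref{lem:exact} shows that Theorem~\ref{thm:maps}(b) just says that the cycles are algebraically equivalent. This is why no obstruction appears in \cite{KT}. It does appear in every higher dimension.

\begin{prop}\label{prop:counter}
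Let $d\ge2$, and let $Z_0,Z_1\subset\P^{d+2}$ be smooth complete intersections of types $(1,8)$ and $(2,4)$. If $d=2$, assume that $k=\mathbb C$ and that both are very general. Then $Z_0$ and $Z_1$ are rationally equivalent, but they have no common tail.
\end{prop}

\begin{proof}
Both have degree $8$, so they are rationally equivalent. For a $d$-sheaf $F$, let $\beta(F)$ be the coefficient of $t^{d-1}/(d-1)!$ in the polynomial $\chi(F(t))$. This defines a homomorphism on $\CK_d(\P^{d+2})$. The canonical sheaves of $Z_0$ and $Z_1$ are $\sO(6-d)$ and $\sO(3-d)$, so Riemann--Roch gives
\[
\beta(\sO_{Z_0})=-4(6-d),\qquad\beta(\sO_{Z_1})=-4(3-d).
\]
The difference is $12$.

On the other hand, $\mathrm{Pic}(Z_i)$ is generated by $\sO(1)$. This is the Grothendieck--Lefschetz theorem for $d\ge3$ \cite[XII]{SGA2} and the Noether--Lefschetz theorem for $d=2$ \cite[XIX]{SGA7}. So for $\tau\in G_{d-1}(Z_i)$, the integer $\beta(\tau)=\deg\cyc(\tau)$ is divisible by $8$. Thus Theorem~\ref{thm:maps}(b) fails.
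\end{proof}

\subsection{Numerical criteria}
\begin{prop}\label{prop:numerical}
Suppose that every numerically trivial cycle of dimension $\le d$ on $X$ is algebraically trivial. Then $\xi\in\CK_d(X)$ is zero if and only if $\chi(\xi\otimes E)=0$ for all vector bundles $E$.
\end{prop}

\begin{proof}
Suppose that the Euler characteristics vanish and that $\xi$ comes from $\CK_j(X)$, $j\le d$, with cycle $z$. For a subvariety $U$ of codimension $j$ we have $z\cdot U=\chi(\xi\cdot[\sO_U])=0$, since $\sO_U$ has a finite locally free resolution. So $z$ is algebraically trivial, and $\xi$ comes from $\CK_{j-1}(X)$ by Lemma~\ref{lem:exact}. We conclude by descending induction.
\end{proof}

The hypothesis holds for flag varieties and for smooth projective toric varieties. On these, Theorems~\ref{thm:hilb} and \ref{thm:integral} therefore apply as soon as the structure sheaves have the same Chern character. On $\P^n$ the condition is equality of Hilbert polynomials. Even there the tail cannot be omitted. A smooth rational quartic in $\P^3$ and the disjoint union of a plane cubic and a line both have Hilbert polynomial $4t+1$. They are not connected in $\Hilb_1^\red(\P^3)$, because the number of connected components is locally constant in a flat proper family of reduced schemes.

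\section{General complete intersections}

\subsection{A Bertini lemma}
We keep the notation of \S\ref{sec:residual}. Thus $p:P\to X$ is a $\P^N$-bundle, $1\le d\le n-2$ and $q=n+N-d$.

\begin{lem}\label{lem:bertini}
Let $\fa\subset\sO_P$ be an ideal whose zero set $S$ has dimension $\le d$ and is finite over $X$. Let $\Sigma$ be a finite set of $d$-points of $X$. For $e\gg0$ and $N\le i\le q$, let $Y$ be the zero scheme of general $y_1,\dots,y_i\in H^0(P,\fa(e))$. Then:
\begin{enumerate}
\item $Y$ has pure codimension $i$, and $Y\setminus S$ is smooth and irreducible;
\item $Y$ is finite over $X$;
\item if $i=q$, then $p$ maps $Y\setminus S$ birationally to a subvariety of $X$ whose generic point is not in $\Sigma$;
\item if $i=q$ and $\sO_P/\fa$ is multiplicity free, then $y_1,\dots,y_q$ generate $\fa$ at each $d$-point of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $e_0$ with $\fa(e_0)$ globally generated, and take $e\ge e_0+n$.

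(1) The sections of $\fa(e)$ define an immersion of $P\setminus S$ in a projective space. Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jouanolou} show that $Y\setminus S$ is smooth and irreducible of dimension $\dim P-i\ge d\ge1$. Since $\dim S\le d$, the scheme $Y$ has codimension $i$ everywhere.

(2) Suppose that $h<N$ and that $y_1,\dots,y_h$ cut every fiber of $p$ in pure dimension $N-h$. Let $\Gamma$ be a component of this intersection over a closed point $x\in X$. It has positive dimension, so it is not contained in $S$, and some $y\in H^0(\fa(e_0))$ is non-zero on it. The products of $y$ with sections of $\sO_P(e-e_0)$ restrict to a space of dimension at least $e-e_0+1>n$ on $\Gamma$. So the sections $y_{h+1}$ which fail to cut down the dimension over $x$ form a finite union of subspaces of codimension $>n$. As $\dim X=n$, a general $y_{h+1}$ cuts down the dimension over every $x$. After $N$ steps all fibers are finite.

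(3) We may assume $N\ge1$ for the birationality. The length two subschemes of $P\setminus S$ which lie in a fiber of $p$ form a family of dimension $n+2N$, and each imposes two conditions on $H^0(\fa(e))$. Those contained in $Y$ therefore form a family of dimension at most $n+2N-2q=2d-n<d$. Hence the fiber of $Y\setminus S\to X$ through a general point is one reduced point, which proves birationality. The inverse images of the closures of the points of $\Sigma$ are proper closed subsets of $P$, so none of them contains a general $Y\setminus S$.

(4) At a $d$-point of $S$, the ideal $\fa$ is the maximal ideal of a regular local ring of dimension $q$. Since $\fa(e)$ is globally generated, $q$ general sections generate it there.
\end{proof}

\end{document}
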